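# The inviscid primitive equations in an open channel under non-local boundary conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Oliger and Sundström observed in 1978 that no local condition at an open lateral boundary makes the inviscid primitive equations well posed. Non-local substitutes have been justified for the linearization at a uniform flow. We prove that the nonlinear equations with one horizontal dimension are locally well posed in $C^\infty$ under a condition of Atiyah–Patodi–Singer type, which is local in time and non-local in the vertical direction. The flow may have any shear with Richardson number above $1/4$, and any number of modes may travel upstream.

## Introduction

Regional models of the ocean and the atmosphere compute the flow in a bounded window. Fluid crosses the sides of the window, and one has to decide what may be prescribed there. The underlying equations are the primitive equations, that is, the stratified Euler equations in the hydrostatic approximation. They carry infinitely many gravity-wave modes. Finitely many outrun the current and travel upstream, while the rest are swept downstream. The incoming part of a solution can therefore only be read off from its whole vertical profile. Oliger and Sundström [12] concluded that local boundary conditions cannot give a well-posed problem.

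Temam and Tribbia [17] and Rousseau, Temam and Tribbia [13] proposed non-local conditions, imposed mode by mode. These are known to be well posed for the linearization at a uniform flow, where the modes decouple; see [13] and also [7]. For the nonlinear equations there is numerical evidence [5]. Kukavica, Temam, Vicol and Ziane [10] treated bounded domains for analytic data, with a different side condition. To our knowledge, the nonlinear open boundary problem for stratified flows has remained unsolved for non-analytic data.

The main obstacle is shear. It couples the modes and destroys the symmetry of the system. When the Miles–Howard condition [9, 11] fails, it can make the equations ill posed [3]. The papers [3, 4] list well-posedness as open even without lateral boundaries, so we prove the interior estimate we need from scratch.

Our approach comes from Lorentzian spin geometry. Drago, Große and Murro [6] and Bär and Gehring [2] impose the spectral conditions of Atiyah, Patodi and Singer [1] on a timelike boundary separately on each time slice. We take this idea from them, together with the plan of passing from one slice to families and then to the evolution problem. We use none of their theorems.

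Here the boundary of a time slice consists of two water columns. Each carries an operator whose spectrum is the set of propagation speeds. We prescribe the component of the time derivative of the solution in the incoming spectral subspace. For finite systems this is the characteristic condition of Hedstrom [8] and Thompson [18].

Theorem 4.2 shows that this nonlinear problem is well posed. We assume Richardson number above $1/4$ and a non-critical flow through the two ends. There is no smallness assumption. We treat a free surface, no rotation and one horizontal dimension, and the bottom and the surface are level sets of the density. The case of two horizontal dimensions remains open.

Section 1 studies the operator of a single column, and Section 2 treats families of such operators. In Section 3 we prove an energy estimate in which the horizontal coordinate is the evolution variable. It rests on a time-dependent version of Howard's substitution.

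Section 4 contains the main theorem. The spectral splitting turns the estimate of Section 3 into a causal solution operator, and a Nash–Moser iteration handles the nonlinearity. In Section 5 we use finite propagation speed to remove an auxiliary hypothesis in the interior. Section 6 gives examples.

## 1. The vertical operator of a water column

We use isopycnal coordinates, as in [4]. The label $r\in[0,1]$ is an affine function of the density, with $r=0$ at the bottom and $r=1$ at the surface. The unknowns are the horizontal velocity $u$ and the height $\eta$ of the level set $r$ above the bottom. They satisfy $\eta|_{r=0}=0$ and

$$\rho(\partial_tu+u\partial_xu)+\partial_xM=F,\qquad \partial_t\eta_r+\partial_x(u\eta_r)=0,\qquad M=\kappa\,\eta|_{r=1}+\int_r^1\eta .\tag{1.1}$$

Here $\rho(r)>0$ is smooth and $\kappa>0$ is a constant. The given smooth force $F(t,x,r)$ may include the effect of topography. We put $a=\eta_r/\rho$. The Richardson number is $a/u_r^2$.

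Let $\mathcal H^\infty$ be the space of smooth pairs $(v,\theta)$ on $[0,1]$ with $\theta(0)=0$. We also write them as triples $z=(v,\theta,\vartheta)$ with $\vartheta=\theta(1)$. Let $\mathcal H^j$ be the completion for the norm $\|v\|_{H^j}+\|\theta\|_{H^j}+|\vartheta|$. Then
$$\mathcal H:=\mathcal H^0=L^2\oplus L^2\oplus\mathbb R .$$
A function $\phi(r)$ acts by multiplication, and by $\phi(1)$ on the third component.

We call $U=(\rho u,\eta)\in\mathcal H^\infty$ a *column*. System (1.1) reads

$$\partial_tU+\partial_x\mathcal F(U)=(F,0),\qquad \mathcal F(U)=\Big(\tfrac12\rho u^2+M,\ \int_0^ru\eta_r\Big).\tag{1.2}$$

The map $\mathcal F$ is quadratic. Put $\mathsf Sg=(0,\int_0^rg,\int_0^1g)$. For $\nu\in\{0,\frac12\}$ define

$$m_\nu(z)=\kappa\vartheta+\int_r^1(\theta-\nu u_rv),\qquad q_\nu(z)=av-(1-\nu)u_r\theta,$$
$$K_\nu z=(m_\nu(z),0,0)+\mathsf Sq_\nu(z).$$

The operators $K_\nu$ map $\mathcal H^j$ to $\mathcal H^{j+1}$, so they are compact on $\mathcal H$. The *vertical operator* is
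$$A=A(U):=\mathcal F'(U)=u+K_0.$$
We also need $\hat A:=u+K_{1/2}$.

**Definition 1.1.** A column is *stable* if $u_r^2<4a$ on $[0,1]$. It is *non-critical* if $u$ has no zero and $A$ is invertible on $\mathcal H$.

**Lemma 1.2.** *Let $U$ be stable.*

(a) *The operator $\hat A$ is selfadjoint for the equivalent scalar product*
$$\langle z,z'\rangle_U=\int_0^1\big(avv'-\tfrac12u_r(v\theta'+\theta v')+\theta\theta'\big)+\kappa\vartheta\vartheta'.$$

(b) *Outside $u([0,1])$, the operators $A$ and $\hat A$ have the same spectrum. It consists of isolated eigenvalues of finite multiplicity. In particular, the spectrum of $A$ is real.*

(c) *Let $U$ be non-critical with $u>0$. Then the negative spectral subspace $E_-$ of $A$ is a finite-dimensional subspace of $\mathcal H^\infty$. On it, $A$ is selfadjoint for the scalar product $\mathsf p(z,z')=-\int_0^1(v\theta_r'+\theta_rv')$.*

*Proof.* (a) The form is positive definite because $u_r^2<4a$. Multiplication by $u$ is symmetric. Integration by parts gives
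$$\langle K_{1/2}z,z'\rangle_U=\int_0^1\big(m_{1/2}(z)q_{1/2}(z')+m_{1/2}(z')q_{1/2}(z)\big).$$

(b) Let $c\in\mathbb C\setminus u([0,1])$ and $W=u-c$. Both $A-c$ and $\hat A-c$ are Fredholm of index zero. We use Howard's substitution [9]. With $m=m_0(z)$ and $p=\int_0^rq_0(z)$, the equation $Az=cz$ says $Wz=-(m,p,p(1))$. Put
$$(\hat z,\hat m,\hat p)=W^{-1/2}(z,m,p).$$
Then $W\hat z=-(\hat m,\hat p,\hat p(1))$, and differentiation gives
$$\hat m_r=-\hat\theta+\tfrac12u_r\hat v,\qquad \hat p_r=a\hat v-\tfrac12u_r\hat\theta .$$
Also $\hat m(1)=\kappa\hat\vartheta$ and $\hat p(0)=0$. Thus $\hat A\hat z=c\hat z$. The computation is reversible. Discreteness follows from analytic Fredholm theory.

(c) The space $E_-$ is finite-dimensional by (b). Its elements are smooth because $K_0$ gains a derivative. We have
$$\mathsf p(Az,z')=-\int_0^1\big(uv\theta_r'+u\theta_rv'+avv'+\theta\theta'\big)-\kappa\vartheta\vartheta',$$
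which is symmetric. An eigenvector with eigenvalue $c<0$ satisfies $(u-c)\theta_r=-av$. Hence $\mathsf p(z,z)=2\int av^2/(u-c)>0$. This excludes Jordan blocks, since an eigenvector in the range of $A-c$ would have $\mathsf p(z,z)=0$. Different eigenspaces are $\mathsf p$-orthogonal. ∎

For a stable non-critical column, let $\Pi_\pm=\Pi_\pm(U)$ be the Riesz projections of $A$ for the positive and the negative spectrum.

Suppose $u>0$. Put $R(c)=(c-A)^{-1}$. Write $\oint$ for $\frac1{2\pi i}\int dc$ around the rectangle $[-c_0,0]\times[-1,1]$, with $c_0$ large. Then

$$R=(c-u)^{-1}(1+K_0R),\qquad \Pi_-=\oint R=\oint(c-u)^{-1}K_0R.\tag{1.3}$$

## 2. Families of vertical operators

### 2.1. Standard setup

For the linear theory we assume the following.

- **(S1)** $U_*$ is a smooth family of stable non-critical columns with $u>0$, parametrized by $x\in[0,L]$.
- **(S2)** $U\colon[0,1]\times[0,L]\to\mathcal H^\infty$ is smooth, and $\sup_{t,x}\|U-U_*\|_{C^1_r}\le\epsilon_*$. It need not solve any equation.
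- **(S3)** An integer $k\ge0$ is fixed, and $[U]_k:=1+\|U\|_{C^{k+n_0}}$, where $n_0$ is large and independent of $k$. Constants $C$ may depend on $k$, on $U_*$ and on a bound for $[U]_0$. They do not depend on higher norms of $U$.

Let $\mathbb T=\mathbb R/P\mathbb Z$, where $P$ is large and depends only on $U_*$. We extend $U$ to $\mathbb T\times[0,L]$ by applying Seeley's reflection operator [15] in $t$ to $U-U_*$. This operator is bounded in every $C^j$ and $H^j$ norm.

We take $\epsilon_*$ so small that all columns of the extension are stable and non-critical, with $u>0$. We also require uniform bounds for $1/u$, for $\hat A^{-1}$, for $R(c)$ on the contour, and for the scalar products of Lemma 1.2. This is possible by compactness of $[0,L]$.

A function is *flat* if it is smooth and vanishes to infinite order at $t=0$.

### 2.2. Coefficients

A family of operators $\mathcal O(t,x)$ is a *coefficient* if, for some $n_1$ and all $\alpha,l$,
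$$\|(\partial_{t,x}^\alpha\mathcal O)z\|_{\mathcal H^l}\le C_{\alpha,l}\sum_{j\le l}\big(1+\|U\|_{C^{|\alpha|+l-j+n_1}}\big)\|z\|_{\mathcal H^j}.$$
It is *regularizing* if the same holds with $\mathcal H^{l+1}$ on the left.

By the interpolation inequalities for $C^j$ norms, sums, products and derivatives of coefficients are coefficients. The resolvent $R(c)$ is a coefficient: use (1.3) and induction on $l$, and then $\partial R=R(\partial A)R$. Hence $\Pi_\pm$ and $\mathcal A:=A^{-1}$ are coefficients. By (1.3), both $\Pi_-$ and $\mathcal A-u^{-1}$ are regularizing. Only finitely many coefficients will occur, and we take $n_0\ge n_1+2$ for all of them.

Let $z$ be a function of $t$ on $\mathbb T$, or a flat function on $[0,s]$. For $n=0,1,2$ put
$$N_n(z)=\|z\|_{H^{k+n}_t\mathcal H}+[U]_k\|z\|_{H^n_t\mathcal H}.$$
In the second case we also write $N_n(z;s)$.

By interpolation, each coefficient is bounded for each $N_n$. The bound is uniform in $s$, because flat functions extend by zero to $t<0$.

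An operator has *order $-1$* if it acts at each $x$ separately and is bounded from $N_n$ to $N_{n+1}$ for $n=0,1$. On intervals we also require it to be causal. The basic example is $\Lambda^{-1}$, where $\Lambda=\mu+\partial_t$. Here $\mu>0$ on $\mathbb T$, and $\mu\ge0$ on intervals.

### 2.3. Decoupling

The linearization of (1.2) is $\mathcal Pz=\partial_tz+\partial_x(Az)$. We put
$$\mathcal M=\mathcal A\mathcal P=\partial_x+\mathcal A\partial_t+\mathcal AA_x,\qquad \mathcal M^d=\Pi_+\mathcal M\Pi_++\Pi_-\mathcal M\Pi_-.$$
The next lemma is the first step of the classical block diagonalization [16].

**Lemma 2.1.** *There is a coefficient $Q$ such that, for each $\mu$,*
$$\mathcal M^d(1+Q\Lambda^{-1})=(1+Q\Lambda^{-1})\mathcal M+\mathcal R$$
*with $\mathcal R$ of order $-1$.*

*Proof.* Since $\Pi_\pm$ commute with $\mathcal A$, the difference $\mathcal E=\mathcal M-\mathcal M^d$ is a coefficient. It is off-diagonal with respect to $\Pi_\pm$. Since $\Lambda^{-1}\partial_t=1-\mu\Lambda^{-1}$, we have $\mathcal R=[\mathcal A,Q]-\mathcal E$ up to terms of order $-1$. It therefore suffices to solve $[A,Q]=-A\mathcal EA$.

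For any $Y$ we have $[A,\oint RYR]=[\Pi_-,Y]$. An off-diagonal operator $Z$ satisfies $Z=[\Pi_-,[\Pi_-,Z]]$. So we may take $Q=-\oint R\,[\Pi_-,A\mathcal EA]\,R$. ∎

## 3. Half-integration along particle paths

We now work on $\mathbb T\times[0,L]$, with the norm
$$\|z\|=\sup_xe^{-\lambda x}\|z(\cdot,x)\|_{L^2(\mathbb T;\mathcal H)}.$$
Scalar functions of $(t,x,r)$ are normed in the same way. Constants are independent of the large parameter $\lambda$.

We extend $u$ smoothly and positively to $x<0$. The functions to which the operators below are applied are extended by zero.

### 3.1. The half-integral

Let $D=\partial_t+u\partial_x$. Let $\Phi(s;t,x,r)$ be the position at time $s$ of the particle on level $r$ that is at $x$ at time $t$. For a smooth kernel $\Gamma(s;t,x,r)$ put
$$I_\Gamma g=\frac1{\sqrt\pi}\int_{-\infty}^t\frac{\Gamma\,g(s,\Phi,r)}{\sqrt{t-s}}\,ds,\qquad I=I_1.$$
The range of integration is bounded because $u>0$. On the third component of $\mathcal H$ we use the paths with $r=1$.

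If $g$ vanishes at $x=0$, then $IDg=DIg$ and $I^2Dg=g$. The letter $V$ stands for any operator of the same form without the factor $(t-s)^{-1/2}$. All kernels that occur have finitely many derivatives controlled by $[U]_0$.

**Lemma 3.1.** (a) *We have*
$$\|I_\Gamma g\|\le C\lambda^{-1/2}\|g\|,\qquad \|Vg\|\le C\lambda^{-1}\|g\|,\qquad \|DVg\|\le C\|g\|.$$
*Moreover $\partial_tI_\Gamma g=I_{\Gamma'}g+I_{\Gamma''}\partial_tg$ for suitable kernels, and similarly for $V$.*

(b) *Let $\Gamma_0$ and $\Gamma_1$ be the values of $\Gamma$ and $\partial_s\Gamma$ at $s=t$. Then*
$$I_\Gamma g=\Gamma_0Ig+VIg.$$
*If $g$ vanishes at $x=0$, then*
$$I_\Gamma Dg=\Gamma_0DIg-\tfrac12\Gamma_1Ig+VIg.$$

*Proof.* (a) Use $x'=\Phi$ as the integration variable. Then $t-s$ is a smooth positive multiple of $x-x'$. For fixed $x,x',r$, the map $t\mapsto s$ is a diffeomorphism of $\mathbb T$. Minkowski's inequality gives the first two bounds, and differentiation under the integral gives the statement on $\partial_t$. The third bound holds because $D$ annihilates $g(s,\Phi,r)$.

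(b) Fix a path and put
$$\mathsf k(s)=\frac1\pi\int_0^1(\partial_s\Gamma)(s+\sigma(t-s))\sqrt{\frac{1-\sigma}{\sigma}}\,d\sigma .$$
Then $\mathsf k(t)=\frac12\Gamma_1$. For $s'<\tau<t$ we have
$$\int_{s'}^\tau\frac{ds}{(t-s)\sqrt{(\tau-s)(s-s')}}=\frac{\pi}{\sqrt{(t-s')(t-\tau)}}.$$
With Fubini's theorem this gives
$$\int_{s'}^t\frac{\mathsf k(s)}{\sqrt{s-s'}}\,ds=\frac{\Gamma(t)-\Gamma(s')}{\sqrt{t-s'}}.$$
Hence $I_\Gamma g=\Gamma_0Ig-\int^t\mathsf k\,Ig\,ds$ along the path. For the second formula, replace $g$ by $Dg$ and integrate by parts. ∎

In particular $\|I(\phi g)\|\le C\|Ig\|$ for smooth functions $\phi$.

### 3.2. Symmetrization

Replacing Howard's factor $(u-c)^{-1/2}$ by $I$ turns $A$ into the selfadjoint operator $\hat A$.

**Lemma 3.2.** *Let $z,f,g$ be smooth in $(t,x,r)$, with $z|_{x=0}=0$ and $\mathcal Pz=f+\mathsf Sg$. For large $\lambda$,*

(a) $\lambda\|Iz\|\le C(\|If\|+\|Ig\|)$,

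(b) $\|I\partial_xz\|\le C(\|I\partial_tz\|+\|If\|+\|Ig\|+\lambda^{-1}\|I\partial_tf\|)$.

*Proof.* Write $f-u_xz=(f_1,f_2,f_3)$. Put $m=m_0(z)$, $q=q_0(z)$ and $\omega=\int_0^r(g-q_x)$. The equation reads
$$Dv+m_x=f_1,\qquad D\theta-\omega=f_2,\qquad D\vartheta-\omega|_{r=1}=f_3.\tag{3.1}$$
Define
$$\tilde m=Im,\qquad \tilde q=Iq-I_{\Phi_r}\omega,\qquad \tilde\omega=I_{\Phi_x}\omega .$$
We have $m_r=-\theta$ and $q_x+\omega_r=g$, so the chain rule gives
$$\tilde m_x=I_{\Phi_x}m_x,\qquad \tilde m_r=-I\theta+I_{\Phi_r}m_x,\qquad \tilde q_x+\tilde\omega_r=I_{\Phi_x}g.\tag{3.2}$$
No terms arise at $x=0$, because $m$ and $q$ vanish there.

At $s=t$ we have $\Phi_x=1$, $\Phi_r=0$ and $\partial_s\Phi_r=u_r$. Let $\mathsf v$ denote any sum of terms $VIh$ with $h\in\{v,\theta,f_1,f_2\}$. Substitute $m_x$ and $\omega$ from (3.1) and apply Lemma 3.1(b). We obtain
$$-\tilde m_r=I\theta-\tfrac12u_rIv+\mathsf v,\qquad \tilde q=aIv-\tfrac12u_rI\theta+\mathsf v.$$

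By stability we can define $\hat z=(\hat v,\hat\theta,I\vartheta)$ through
$$\hat\theta-\tfrac12u_r\hat v=-\tilde m_r,\qquad a\hat v-\tfrac12u_r\hat\theta=\tilde q .$$
Then $\hat z=Iz+\mathsf v$. Thus $\hat z$ is $C^1$ in $(t,x)$ and vanishes at $x=0$. Since $\tilde m|_{r=1}=\kappa I\vartheta$, we have exactly
$$m_{1/2}(\hat z)=\tilde m,\qquad q_{1/2}(\hat z)=\tilde q.$$

Let $O$ denote any term of norm at most $C(\|Iz\|+\|If\|+\|Ig\|)$. Then $D\mathsf v=O$. So (3.1), (3.2) and Lemma 3.1 give
$$D\hat v+\tilde m_x=O,\qquad D\hat\theta-\tilde\omega=O,\qquad DI\vartheta-\tilde\omega|_{r=1}=O .$$
Also $\tilde\omega=\int_0^r(I_{\Phi_x}g-\tilde q_x)$. Together these equations say $D\hat z+\partial_x(K_{1/2}\hat z)=O$, that is,
$$\partial_x\hat z+\hat A^{-1}\partial_t\hat z=O.\tag{3.3}$$

Pair (3.3) with $\hat z$ in $\langle\cdot,\cdot\rangle_U$ and integrate over $\mathbb T$. By Lemma 1.2(a) the time derivative contributes only a term of order zero. Gronwall's lemma in $x$ gives $\lambda\|\hat z\|\le C\|O\|$. Since also $\lambda\|\mathsf v\|\le C(\|Iz\|+\|If\|)$, statement (a) follows.

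For (b), Lemma 3.1 yields
$$\|\partial_t\hat z\|\le C\big(\|Iz\|+\|I\partial_tz\|+\lambda^{-1}(\|If\|+\|I\partial_tf\|)\big).$$
By (3.3), the same bound holds for $D\hat z$, up to a term $O$. Finally $IDz=D\hat z+O$ and $\partial_xz=u^{-1}(Dz-\partial_tz)$. ∎

### 3.3. The estimate in the horizontal direction

**Proposition 3.3.** *Let $\mathcal L$ be $\mathcal M$ or $\mathcal M^d$. Let $z\colon\mathbb T\times[0,L]\to\mathcal H$ be smooth with $z|_{x=0}=0$. For $\lambda\ge C$,*
$$\lambda\sup_xe^{-\lambda x}N_0(z)\le C\sup_xe^{-\lambda x}N_1(\mathcal Lz).$$

*Proof.* We first treat $\mathcal M$. By density we may assume that $z$ takes values in $\mathcal H^\infty$. Put $f=\mathcal Pz$, $y=\partial_t^kz$ and $\|z\|_j=\sum_{i\le j}\|\partial_t^iz\|$. Let
$$E=\|f\|_{k+1}+\|z\|_k+[U]_k(\|f\|_0+\|z\|_0),\qquad X=\|I\partial_ty\|+\|I\partial_xy\|.$$

The operator $m_0$ does not depend on $U$. Hence Leibniz' rule gives
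$$\mathcal P\partial_t^jz=f_{(j)}+\mathsf Sg_{(j)}.$$
Here $f_{(j)}-\partial_t^jf$ and $g_{(j)}$ are sums of products of derivatives of $u,u_r,a$ with components of $\partial_t^iz$ and $\partial_x\partial_t^iz$, $i<j$.

For $i<k$ we eliminate $\partial_x\partial_t^iz$ by means of $\partial_xz=\mathcal A(f-\partial_tz-A_xz)$. Interpolation then gives $\|f_{(k)}\|+\|g_{(k)}\|\le CE$. Each of $f_{(k+1)}$, $g_{(k+1)}$ and $\partial_tf_{(k)}$ has two parts. One has norm at most $CE$. The other consists of components of $\partial_xy$ multiplied by first derivatives of $u,u_r,a$.

Apply Lemma 3.2(a) to $\partial_ty$ and Lemma 3.2(b) to $y$. We get
$$X\le C(\lambda^{-1}X+\lambda^{-1/2}E).$$
Since $y=I(IDy)$, it follows that $\lambda\|y\|\le CE$. Summing over the orders up to $k$ gives
$$\lambda\|z\|_k\le C\big(\|f\|_{k+1}+[U]_k(\|f\|_0+\|z\|_0)\big).$$
For $k=0$ this implies $\lambda\|z\|_0\le C\|f\|_1$. The two inequalities prove the claim for $\mathcal M$.

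For $\mathcal M^d$, choose $\mu$ so large that $Q\Lambda^{-1}$ has norm at most $\frac12$ for $N_0$ and $N_1$. Put $z'=(1+Q\Lambda^{-1})^{-1}z$. Lemma 2.1 gives
$$N_1(\mathcal Mz')\le C\big(N_1(\mathcal M^dz)+N_0(z')\big).$$
Apply the first part to $z'$ and absorb the last term by increasing $\lambda$. ∎

## 4. Initial boundary value problems

Put $\Pi_{\rm in}=\Pi_+$ at $x=0$ and $\Pi_{\rm in}=\Pi_-$ at $x=L$. At each end, let $g$ be a given smooth $\mathcal H^\infty$-valued function of $t$. We consider

$$\begin{cases}\partial_tU+\partial_x\mathcal F(U)=(F,0),\\ U|_{t=0}=U_0,\\ \Pi_{\rm in}(U)(\partial_tU-g)=0\quad\text{at }x=0\text{ and }x=L.\end{cases}\tag{4.1}$$

Solutions are understood to be stable everywhere and non-critical at the two ends. The first two lines determine the Taylor series of $U$ at $t=0$. By Borel's lemma there is a smooth function $\bar U$ with this series.

**Definition 4.1.** The data $(U_0,F,g)$ are *compatible* if $\Pi_{\rm in}(\bar U)(\partial_t\bar U-g)$ is flat at both ends.

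Compatibility is necessary for a smooth solution to exist. It restricts only the Taylor series of $g$ at $t=0$.

**Theorem 4.2.** *Let $(U_0,F,g)$ be smooth and compatible. Assume that $U_0(x)$ is stable for all $x\in[0,L]$ and non-critical for $x=0$ and $x=L$.*

*Then there is $T>0$ such that (4.1) has a unique smooth solution on $[0,T]\times[0,L]\times[0,1]$. For some $N$, the same $T$ works for all smooth compatible data in a $C^N$-neighbourhood. On this neighbourhood the solution depends continuously on the data in the $C^\infty$ topology.*

In this section we prove the theorem under the extra assumption that $U_*=U_0$ satisfies (S1). Section 5 removes this assumption. Subsections 4.1 and 4.2 are linear and use the standard setup.

### 4.1. The right-moving part

Proposition 3.3 carries no information about the direction of time. This information comes from the spectral projection. Fix $\varepsilon\in(0,\frac12)$, depending only on $U_*$, such that the positive spectrum of $\mathcal A$ lies above $2\varepsilon$.

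**Proposition 4.3.** *Let $f=\Pi_+f$ be flat on $[0,1]\times[0,L]$. There is a unique flat $y=\Pi_+y$ with $\mathcal M^dy=f$ and $y|_{x=0}=0$. The value $y(t_0,x_0)$ depends only on the values of $f$ in*
$$\{x\le x_0,\ t\le t_0-\varepsilon(x_0-x)\}.$$
*For all $s\le1$ and $\lambda\ge C$,*
$$\lambda\sup_xe^{-\lambda x}N_0(y;s)\le C\sup_xe^{-\lambda x}N_1(f;s).$$

*Proof.* We first solve on $\mathbb T\times[0,L]$, with $f$ supported in $0\le t\le2$.

*(1) Analytic coefficients.* Suppose that $U$ is a trigonometric polynomial in $t$ and a polynomial in $x$. The coefficients of $\mathcal M^d$ then extend holomorphically to a strip $|\operatorname{Im}t|<\sigma_0$. On bounded holomorphic functions, $\partial_t$ has norm at most $(\sigma-\sigma')^{-1}$ from the strip of width $\sigma$ to that of width $\sigma'$.

Picard iteration in $x$ therefore converges whenever the source and the Cauchy value are trigonometric polynomials in $t$. It does so on an interval whose length is independent of these data and of the starting point.

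Proposition 3.3 holds on every such interval, after subtracting the Cauchy value. By density we can solve there for all smooth data. Finitely many steps give a solution on $[0,L]$. The function $\Pi_-y$ solves the homogeneous problem, so it vanishes.

*(2) Domain of dependence.* Keep $U$ analytic. Since $\Pi_-y=0$, we have $\tilde{\mathcal M}y=f$ for
$$\tilde{\mathcal M}=\mathcal M^d+(1-\mathcal A)\Pi_-\partial_t\Pi_- .$$
In the coordinates $(\tau,x)$ with $\tau=t-\varepsilon x$, the coefficient of $\partial_\tau$ in $\tilde{\mathcal M}$ is $\mathcal A\Pi_++\Pi_--\varepsilon$. Its spectrum lies in a fixed interval $[\varepsilon,b]$. Thus every curve $x=\phi(\tau)$ with $\phi'<1/b$ is non-characteristic, meaning that the coefficient of the transversal derivative is invertible.

Holmgren's theorem holds for such curves, with its usual proof. Suppose a solution of the homogeneous equation vanishes on one side of the curve near a point. After an analytic change of variables, the point is the origin, the equation can be solved for $\partial_\xi y$, and $y$ is supported in $\{\xi\ge\zeta^2\}$. Picard iteration solves the adjoint equation near $\{\zeta^2\le\xi\le\delta\}$, with zero values on $\xi=\delta$ and any polynomial source. Here $\delta$ does not depend on the polynomial. Pairing with $y$ shows that $y$ vanishes near the point.

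Now let $t_0\le1$ and $\tau_0=t_0-\varepsilon x_0$. Suppose $f$ vanishes where $x\le x_0$, $\tau\le\tau_0$ and $t>2-P$. Extend $y$ by zero to $x<0$.

Let $\tau_1<\tau_0$ and $x_1<x_0$ be close to $\tau_0$ and $x_0$. Choose a bump function $0\le\phi<x_0$, supported in $\tau<\tau_0$, with $\phi'<1/b$ and $\phi(\tau_1)>x_1$. It rises slowly and falls quickly. For large $P$ its graph lies in $t>2-P$. Sweeping with the curves $x=\sigma\phi(\tau)$, $0\le\sigma\le1$, gives $y(\tau_1,x_1)=0$. By continuity $y$ vanishes at $(t_0,x_0)$.

*(3) Smooth coefficients.* Approximate $U$ in $C^\infty$ by functions $U_n$ as in (1), and replace $f$ by $\Pi_+(U_n)f$. By Proposition 3.3 the solutions $y_n$ are bounded for every $k$. Applied to differences, the same proposition shows that they converge for every $k$. The limit solves the equation and inherits (2). It is smooth in $x$ by the equation.

*(4) Time intervals.* Given a flat $f$ on $[0,s]$, extend it by reflection at $t=s$, cut off, and apply $\Pi_+$. The extension is supported in $[0,2]$, and it is bounded in $N_1$ uniformly in $s$. By (2), the solution is flat and its restriction to $[0,s]$ does not depend on the extension. Proposition 3.3 gives the estimate.

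For uniqueness, extend a solution of the homogeneous problem in the same way. Its source vanishes for $t\le1$, so (2) applies. ∎

### 4.2. The linearized problem

Let $|z|_k$ be the $H^k$ norm of $(v,\theta_r)$ in all variables. We use the same notation for boundary data.

**Proposition 4.4.** *Let $B$ be a coefficient at each end, and let $f,g$ be flat with values in $\mathcal H^\infty$. The problem*
$$\mathcal Mz=f,\qquad \Pi_{\rm in}(\partial_tz-Bz-g)=0\ \text{ at }x=0,L$$
*has a unique flat solution with values in $\mathcal H^\infty$. The solution operator is causal. For some $d$ independent of $k$,*
$$|z|_k\le C\big(|(f,g)|_{k+d}+[U]_{k+d}|(f,g)|_d\big).$$

*Proof.* *(1) Reformulation.* Let $\mathcal U=1+Q\partial_t^{-1}$. This Volterra operator is invertible, and $\mathcal U^{-1}-1$ has order $-1$ by Gronwall's lemma. Put $y=\mathcal Uz$ and $y_\pm=\Pi_\pm y$. By Lemma 2.1 the equation becomes
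$$\mathcal M^dy_\pm=\Pi_\pm(\mathcal Uf+\mathcal R\mathcal U^{-1}y).\tag{4.2}$$

At either end write $\Pi=\Pi_{\rm in}$, $y_{\rm in}=\Pi y$ and $y_{\rm out}=y-y_{\rm in}$. The boundary condition becomes
$$\partial_ty_{\rm in}=(\partial_t\Pi)y+\Pi(g+\mathcal Oy),\qquad \mathcal O=B\mathcal U^{-1}-\partial_t(\mathcal U^{-1}-1).$$
The operator $\mathcal O$ is causal and bounded for $N_0$ and $N_1$. Given $g$ and $y_{\rm out}$, this is a Volterra equation for $y_{\rm in}$. Its solution stays in the range of $\Pi$, because $e=(1-\Pi)y_{\rm in}$ satisfies $\partial_te=-(\partial_t\Pi)e$. Hence the boundary conditions are equivalent to
$$y_+|_{x=0}=\mathcal Q_0(g,y_-|_{x=0}),\qquad y_-|_{x=L}=\mathcal Q_L(g,y_+|_{x=L}),\tag{4.3}$$
with $\mathcal Q_0$ and $\mathcal Q_L$ of order $-1$.

*(2) The two solution operators.* By Lemma 1.2(c), the restriction of $\mathcal M^d$ to $E_-$ is a finite symmetric hyperbolic system with $\mathcal A\le-\delta$, for some $\delta\in(0,1]$. We solve it from $x=L$ towards $x=0$. The usual energy estimate on the domain of dependence gives
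$$N_1(y_-(x);s)\le CN_1\big(y_-(L);s-\delta(L-x)\big)+C\int_x^LN_1\big(\mathcal M^dy_-(x');s-\delta(x'-x)\big)\,dx'.$$

Introduce the norms
$$\|y\|_{(n)}=\sup_{x,s}e^{-\lambda x-\lambda s/\delta}N_n(y(x);s).$$
Boundary values carry the weight of their end. For flat functions $\|y\|_{(n)}\le C\lambda^{-1}\|y\|_{(n+1)}$. The last estimate yields
$$\|y_-\|_{(1)}\le C\big(\|y_-|_{x=L}\|_{(1)}+\|\mathcal M^dy_-\|_{(1)}\big).$$

For the other component we subtract $\Pi_+(t,x)\,y_+(t,0)$ and use Proposition 4.3. This yields
$$\lambda\|y_+\|_{(0)}\le C\big(\|y_+|_{x=0}\|_{(2)}+\|\mathcal M^dy_+\|_{(1)}\big).$$

*(3) Contraction.* Insert $y$ into the right-hand sides of (4.2) and (4.3), and call the resulting solution $y'$. With $E=\|f\|_{(1)}+\|g\|_{(1)}$, step (2) gives
$$\|y'_+\|_{(0)}\le C\lambda^{-1}\big(\|y_+\|_{(0)}+\|y_-\|_{(1)}+E\big),$$
$$\|y'_-\|_{(1)}\le C\big(\|y_+\|_{(0)}+\lambda^{-1}\|y_-\|_{(1)}+E\big).$$
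For large $\lambda$, the map $y\mapsto y'$ is therefore a contraction for the norm $\|y_+\|_{(0)}+\lambda^{-1/2}\|y_-\|_{(1)}$.

The map itself does not depend on $k$ or $\lambda$, so its iterates converge for every $k$. We obtain a unique flat solution with values in $\mathcal H$. The solution operator is causal, and
$$\sup_xN_0(z)\le C\big(\sup_xN_1(f)+N_1(g)\big).\tag{4.4}$$

*(4) Regularity in $r$ and $x$.* At $x=0$ we have
$$\partial_tz=\Pi_-\partial_tz+\Pi_+(Bz+g).$$
In the interior we have
$$(\partial_x+u^{-1}\partial_t+u^{-1}u_x)z=f+\mathcal O_1\partial_tz+\mathcal O_2z,$$
where $\mathcal O_1$ and $\mathcal O_2$ are regularizing. Recall that $\Pi_-$ is regularizing too. If $z$ is smooth with values in $\mathcal H^j$, the first equation shows that $z|_{x=0}$ is smooth with values in $\mathcal H^{j+1}$. Integrating the second along particle paths shows the same for $z$.

For the estimate, differentiate both equations once in $r$. In the $H^{k-1}$ norm in $(t,r)$, the right-hand sides of the resulting equations for $\partial_rz$ are bounded by
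$$C\big(\|z\|_{H^k_{t,r}}+\|(f,g)\|_{H^k_{t,r}}+[U]_k\|(z,f,g)\|_{L^2_t\mathcal H}\big).$$
Moreover
$$\|z\|_{H^k_{t,r}}\le C\big(\|\partial_rz\|_{H^{k-1}_{t,r}}+N_0(z)\big).$$
Apply Gronwall's lemma in $t$ to the first equation. Then apply the transport estimate and Gronwall's lemma in $x$ to the second. Together with (4.4), this bounds all derivatives in $(t,r)$ in the required form.

Finally, the equation $\partial_xz=f-\mathcal A\partial_tz-\mathcal AA_xz$ trades each $x$-derivative for one $t$-derivative. ∎

**Remark 4.5.** The uniqueness statements of Propositions 4.3 and 4.4 also hold on short intervals $[0,\tau]$ on which $U$ is close enough to $U_*$. Extend the coefficients and the solution to $[0,1]$ by reflection, and use causality.

### 4.3. Existence of smooth solutions

*(1) Approximate solution.* Let $\chi$ be a cutoff function equal to $1$ on $[0,1]$ and supported in $[0,2)$. Write the Borel function as
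$$\bar U=\sum_j\chi(\sigma_jt)\,t^jU_j/j!.$$
Choose the $\sigma_j$ so large that $\bar U$ is $\epsilon_*/2$-close to $U_*$ and, for $j\ge1$, the $j$-th term has $C^{j-1}$ norm at most $2^{-j}$. Each norm of $\bar U$ is then bounded in terms of finitely many derivatives of the data.

Put $\mathcal N(U)=\partial_tU+\partial_x\mathcal F(U)-(F,0)$ and $\chi_T(t)=\chi(t/T)$. Modify the boundary data to
$$\tilde g=g+(1-\chi_T)\,\Pi_{\rm in}(\bar U)(\partial_t\bar U-g).$$
For flat $Z$ and $U=\bar U+Z$, define
$$\Psi(Z)=\Big(\mathcal N(U)-(1-\chi_T)\mathcal N(\bar U),\ \ \Pi_{\rm in}(U)(\partial_tU-\tilde g)\Big).$$

A zero of $\Psi$ solves (4.1) on $[0,T]$. The residuals of $\bar U$ are flat, so $\Psi(Z)$ is flat and $|\Psi(0)|_0\le CT$. For the same reason, all constants below are uniform in $T$.

*(2) The Newton step.* Enlarge $d$, and let $|Z|_{2d}\le\delta$ with $\delta$ small. Then (S2) holds, and by Section 2.2,
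$$|\Psi(Z)|_k\le C_k(1+|Z|_{k+d}).\tag{4.5}$$

Write $\Psi(Z)=(\Psi_1,\Psi_2)$, $\Pi=\Pi_{\rm in}(U)$ and $G=\partial_tU-\tilde g$. The derivative of $\Pi$ in the direction $Y$ satisfies
$$\Pi'[Y]G=\pm\oint R\,\mathcal F''(Y,RG)=:-BY.$$
Since $\mathcal F''(Y,Y')=(A(Y')-A(0))Y$, the operator $B$ is a coefficient. By Proposition 4.4 we can solve
$$\mathcal PY=-\Psi_1,\qquad \Pi(\partial_tY-BY+\Psi_2)=0,$$
and
$$|Y|_k\le C_k\big(|\Psi(Z)|_{k+d}+|Z|_{k+d}|\Psi(Z)|_d\big).\tag{4.6}$$

The first component of $\Psi(Z)+\Psi'(Z)Y$ vanishes. The second equals
$$(1-\Pi)\Pi'[Y]G=\Pi'[Y]\Pi G=\Pi'[Y]\Psi_2,$$
which is quadratically small. If $Z+Y'$ also lies in the ball, Taylor's formula gives
$$|\Psi(Z+Y')|_0\le C\big(|Y'|_d^2+|Y|_d|\Psi(Z)|_d+|Y'-Y|_d\big).\tag{4.7}$$

*(3) Iteration.* We follow the scheme of Saint Raymond [14]. There are smoothing operators $S_\Theta$ on flat functions such that, for $j\le k$,
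$$|S_\Theta Y|_k\le C\Theta^{k-j}|Y|_j,\qquad |Y-S_\Theta Y|_j\le C\Theta^{j-k}|Y|_k.$$
To construct them, extend $(v,\theta_r)$ by zero to $t<0$ and by reflection across the other faces. Then convolve with a rescaled Schwartz function that is supported in $t\ge0$, has integral one, and has vanishing higher moments.

Let $\Theta_{n+1}=\Theta_n^{5/4}$ with $\Theta_0\ge2$. Put $Z_0=0$ and $Z_{n+1}=Z_n+S_{\Theta_n}Y_n$, where $Y_n$ is the Newton step at $Z_n$. We show by induction that
$$|Z_n|_{2d}\le\delta,\qquad |\Psi(Z_n)|_0\le\Theta_n^{-4}.$$

By (4.5) and (4.6),
$$1+|Z_{n+1}|_{k+2d}\le C_k\Theta_n^{2d}(1+|Z_n|_{k+2d}).$$
Put $\ell=8d+4$, so that $\Theta_{n+1}^\ell=\Theta_n^{\ell+2d+1}$. The product $\prod_n\max(1,C_k/\Theta_n)$ is bounded independently of $\Theta_0$. Hence
$$|Z_n|_k+|Y_n|_k+|\Psi(Z_n)|_k\le C_k\Theta_n^\ell\quad\text{for all }k.$$

Interpolation with the induction hypothesis gives $|\Psi(Z_n)|_k\le C_k\Theta_n^{-3}$ for all $k$. Then (4.6) gives $|Y_n|_d\le C\Theta_n^{-3}$. A second interpolation gives $|Y_n|_k\le C_k\Theta_n^{-2}$ for all $k$.

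For large $\Theta_0$ it follows that $|Z_{n+1}|_{2d}\le C\sum_j\Theta_j^{-2}\le\delta$. Also $|(1-S_{\Theta_n})Y_n|_d\le C\Theta_n^{-6}$, so (4.7) gives
$$|\Psi(Z_{n+1})|_0\le C\Theta_n^{-6}\le\Theta_{n+1}^{-4}.$$

We start the induction by choosing $T$ so small that $|\Psi(0)|_0\le\Theta_0^{-4}$. The sequence $Z_n$ converges in every norm to a zero of $\Psi$.

Only finitely many constants enter the choice of $\Theta_0$ and $T$. Likewise, each norm of the solution is bounded in terms of finitely many derivatives of the data.

### 4.4. Uniqueness and continuous dependence

Let $U_1$ and $U_2$ be smooth solutions with the same data. They have the same Taylor series at $t=0$, so $Z=U_1-U_2$ is flat. Put $U=\frac12(U_1+U_2)$. Since $\mathcal F$ is quadratic, $\mathcal PZ=0$ for the linearization at $U$.

At the ends, with $G_i=\partial_tU_i-g$,
$$\Pi_{\rm in}(U)\partial_tZ=\big(\Pi_{\rm in}(U)-\Pi_{\rm in}(U_1)\big)G_1-\big(\Pi_{\rm in}(U)-\Pi_{\rm in}(U_2)\big)G_2 .$$
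By the resolvent identity, the right-hand side has the form $BZ$ for a coefficient $B$. Proposition 4.4 and Remark 4.5 give $Z=0$ for a short time. The argument can be repeated at any later time, so $U_1=U_2$.

Now consider compatible data that converge in $C^\infty$ within the neighbourhood. By Section 4.3 the solutions are bounded in every $C^k([0,T]\times[0,L]\times[0,1])$. By the Arzelà–Ascoli theorem and uniqueness, they converge to the solution with the limiting data. This proves Theorem 4.2 under (S1).

## 5. Finite propagation speed and the general case

The equations have two symmetries. The reflection $x\mapsto-x$, $u\mapsto-u$ interchanges $\Pi_+$ and $\Pi_-$. The Galilean transformation $x\mapsto x+\beta t$, $u\mapsto u+\beta$ replaces $A$ by $A+\beta$. For large $\beta$, any compact family of stable columns then satisfies (S1), with $\Pi_-=0$.

**Proposition 5.1.** *Two smooth stable solutions of (1.2) with the same initial values on an open interval $J$ coincide near $\{0\}\times J$. Near a given point, the size of this neighbourhood is uniform for solutions that are bounded in $C^2$ and have initial values close to a fixed one.*

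*Proof.* Pass to a frame in which $\Pi_-=0$, so that $\mathcal M^d=\mathcal M$. Work on a small rectangle whose base contains the given point $x_0$ in its interior. As in Section 4.4, the difference $Z$ is flat and solves $\mathcal MZ=0$.

Let $\phi(x)$ vanish near the left side of the rectangle and equal $1$ for $x\ge x_1$, where $x_1<x_0$. Then $\mathcal M(\phi Z)$ is supported in $\{x\le x_1,\ t\ge0\}$. By Proposition 4.3 and Remark 4.5, $Z$ vanishes for $0\le t\le\varepsilon(x-x_1)$. The height of the rectangle is restricted only by (S2). ∎

*Proof of Theorem 4.2 in general.* Non-criticality is an open condition. Choose $l>0$ such that $U_0$ is non-critical on $[0,3l]$ and on $[L-3l,L]$. On each of these intervals (S1) holds, after a reflection if necessary. On $[l,L-l]$ it holds after a Galilean transformation.

At each artificial end we prescribe the time derivative of $\bar U$, taken in the frame in use. These data are compatible. Section 4 then gives three solutions. By Proposition 5.1 they agree near $x=2l$ and $x=L-2l$ for a short time, so they fit together to a solution of (4.1). The time of existence and all bounds are uniform as before.

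Let $U_1$ and $U_2$ be two solutions. By Proposition 5.1 they agree for a short time on a neighbourhood of $[2l,L-2l]$. On $[0,2l]$ both therefore solve (4.1), with $g=\partial_tU_1$ at $x=2l$. By Section 4.4 they agree there too, and likewise on $[L-2l,L]$. Repeating the argument at later times gives uniqueness. Continuous dependence follows from the uniform bounds as in Section 4.4. ∎

## 6. Examples

**Example 6.1 (Checking non-criticality).** Suppose $u$ has no zero. Eliminating $v$ and $\theta$ from $Az=0$ shows that the column is non-critical exactly when
$$-m''=\frac{a}{u^2}\,m,\qquad m'(0)=0,\qquad m(1)+\kappa m'(1)=0$$
has only the trivial solution.

If $u>0$ and some mode travels upstream, then $\Pi_-$ is a non-zero operator of finite rank with smooth range. In that case the boundary condition is non-local in $r$, in agreement with [12].

**Example 6.2 (Uniform currents).** Let $u=\bar u>0$ be constant. The eigenvalues of $A$ are $\bar u\pm c_n$, where $c_n\searrow0$ are the gravity-wave speeds. The projection $\Pi_-$ selects the modes $\bar u-c_n$ with $c_n>\bar u$.

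For the linearized equations, the boundary condition prescribes the amplitudes of these modes at the outflow end and all other amplitudes at the inflow end. These are the free-surface analogues of the modal conditions in [13, 17].

**Example 6.3 (Nesting).** Let $U^{\rm host}$ be a smooth stable solution in a larger channel that is non-critical at $x=0$ and $x=L$. Take its initial values and $g=\partial_tU^{\rm host}$. By uniqueness, the regional problem (4.1) reproduces $U^{\rm host}$ exactly. By continuous dependence, small smooth compatible errors in the data cause small errors in the solution on $[0,T]$.
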